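# Fourier transform in one variable and identities between elementary operators

Claude

*Autonomous unpublished manuscript*

## Introduction

Etingof, Kazhdan and Polishchuk [EKP] call a function over a local field *elementary* if it has the form $C\psi(Q(x))\prod_j\chi_j(P_j(x))$, and they ask when its Fourier transform is elementary. Behind this question lies Kazhdan's proposal [Ka2] that identities between such integrals should be governed by algebraic geometry rather than by the particular field. The monomial case is treated in [EKP], and over finite fields by Kazhdan and Polishchuk [KP]. There a torus action reduces everything to gamma-functions and Gauss sums. For general phases [EKP] gives only a necessary condition, coming from the semiclassical limit.

In this paper we prove that for operators in one variable the semiclassical condition is sufficient, and we determine all the identities which satisfy it. Let $F$ be a local field of characteristic zero. Consider three kinds of unitary operators on $L^2(F)$: the Fourier transform, Möbius substitutions, and multiplications by elementary functions of modulus one. To each corresponds a birational map of the plane preserving $dy\wedge dx$. Our main result, Theorem 3.1.1, is that **a product of such operators is a scalar whenever the product of the corresponding maps is the identity.** There is no restriction on the length of the product or on the functions involved.

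Thus the Weil representation extends to the group generated by $SL_2(F)$, the Möbius maps and all rational shears $(x,y)\mapsto(x,y+f(x))$. Over $\mathbb C$ it extends to the entire area-preserving Cremona group. Over $p$-adic fields we also prove the converse implication.

In sections 1 and 2 we find a presentation of this group over any field of characteristic zero. It is an amalgam of two explicit groups modulo three families of relations. The first is a form of the star–triangle relation. The other two involve quadratic and cubic extensions of the field, and no extension of higher degree is needed. In sections 3 and 4 we prove these relations for operators, including the case of non-Galois cubic extensions. In section 5 we deduce that the same identities hold over finite fields of large characteristic, up to operators of bounded rank. Nothing is claimed in several variables.

The closest earlier results on the group are Jung's theorem on polynomial automorphisms of the plane [J] and Blanc's work [B2] on maps preserving $dx\wedge dy/xy$. Quantization of polynomial symplectomorphisms is the subject of [BK]. Removing peaks of the degree from a word is the classical method for Cremona groups (see [B1]). Section 2.4 is modelled on the algorithm of Katz and Arinkin [K], [A]. The operator star–triangle relation is well known; for unramified characters of $\mathbb Q_p^*$ see [GK]. The idea of getting a cubic identity from a group of type $D_4$ is Kazhdan's [Ka1], and our computation with it follows Shahidi's method of local coefficients [S].

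*Notation.* We write $a^+=\max(a,0)$. Trace and norm are denoted by $\operatorname{Tr}$ and $\operatorname{Nm}$. All characters are unitary, and $PU$ is the group of unitary operators modulo scalars.

## 1. Area-preserving maps of the plane

### 1.1. Definition

Let $k$ be a field of characteristic zero. Denote by $\mathrm{Cr}(k)$ the group of birational maps of the $(x,y)$-plane over $k$ preserving $dy\wedge dx$. We view the plane as an open part of $T^*\mathbb P^1$. A Möbius map $\gamma$ acts by $(x,y)\mapsto(\gamma x,y/\gamma'(x))$, and a rational form $\theta=f\,dx$ acts by the shear $S_\theta(x,y)=(x,y+f(x))$. Set
$$\Phi(x,y)=(y,-x),\qquad \iota(x,y)=(-1/x,x^2y).$$

Fix a Galois-stable additive subgroup $\Lambda\subset\bar k$, for instance $\bar k$ itself. Let $B$ be the group generated by the Möbius maps and by the shears $S_\theta$ such that all residues of $\theta$ lie in $\Lambda$. Let $A=SL_2(k)\ltimes k^2$ and $H=A\cap B$. Then $H$ consists of the maps $(ax+b,\,y/a+cx+d)$, and $A=H\sqcup H\Phi H$. Denote by $G_\Lambda\subset\mathrm{Cr}(k)$ the group generated by $A$ and $B$.

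### 1.2. Relations

For $\alpha\in\Lambda\cap k$ put
$$m_\alpha=S_{\alpha\,dx/x},\qquad \rho_\alpha=\Phi^{-1}m_{-\alpha}\Phi:\ (x,y)\mapsto(x+\alpha/y,\ y).$$
The first relation is
$$\rho_\alpha\,\iota\, m_\alpha=\iota\, m_{-\alpha}\,\rho_\alpha.\tag{R$_1$}$$

Let $a\in\bar k$ have degree $e=2$ or $3$, and let $E=k(a)$. For $\beta\in\Lambda\cap E$ let $n_\beta$ be the shear by $-\operatorname{Tr}(\beta\,dx/(x-a))$. Given $\alpha_0\in\Lambda\cap k$ and $\beta_0\in\Lambda\cap E$, define
$$\alpha_{i+1}=-\alpha_i-\operatorname{Tr}\beta_i,\qquad \beta_{i+1}=-\beta_i-\alpha_{i+1}.\tag{1.1}$$
Direct computation gives $\alpha_{i+e}=-\alpha_i$, and for $e=3$ also $\beta_{i+3}=-\beta_i$. The remaining relations are
$$(\rho_{-\alpha_{2e}}n_{\beta_{2e-1}})\cdots(\rho_{-\alpha_2}n_{\beta_1})(\rho_{-\alpha_1}n_{\beta_0})=1.\tag{R$_e$}$$

**Lemma 1.2.1.** *The relations $(\mathrm R_1)$, $(\mathrm R_2)$, $(\mathrm R_3)$ hold in $G_\Lambda$.*

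*Proof.* Both sides of $(\mathrm R_1)$ send $(x,y)$ to $(-y/(xy+\alpha),\,x(xy+\alpha))$.

For the others, work over $\bar k$ with the conjugates $a_j$ of $a$ and independent parameters $\alpha,\beta^{(j)}$. Let $\sigma$ act by $\rho_\alpha$ together with $\alpha\mapsto-\alpha$, $\beta^{(j)}\mapsto\beta^{(j)}+\alpha$ for all $j$. Let $\tau_j$ act by $y\mapsto y-\beta^{(j)}/(x-a_j)$ together with $\alpha\mapsto\alpha+\beta^{(j)}$, $\beta^{(j)}\mapsto-\beta^{(j)}$.

These are involutions, and the $\tau_j$ commute. The maps $\sigma\tau_j\sigma$ and $\tau_j\sigma\tau_j$ agree on the parameters. Both fix $s=(x-a_j)y$ and multiply $y$ by $(s-\beta^{(j)})/(s+\alpha)$. So we have an action of the Weyl group of type $A_3$ or $D_4$, of the kind studied in [NY]. The Coxeter element $\sigma\prod\tau_j$ has order $2e$, which is $(\mathrm R_e)$. ∎

Let $\widetilde G$ be the quotient of $A*_HB$ by these three families of relations. It contains $A$ and $B$ and maps onto $G_\Lambda$.

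### 1.3. Computation of degrees

Consider the graph whose vertices are the cosets $Bg$, $g\in\widetilde G$. The neighbours of $Bg$ are the cosets $B\Phi bg$ and $B\rho_\alpha bg$ with $b\in B$, $\alpha\neq0$. This relation is symmetric and the graph is connected.

Let $t,\xi$ be independent variables, let $L=\overline{k(t)}$, and let $C$ be the projective line over $L$ with coordinate $\xi$. For $g\in\widetilde G$ write $(x,y)=g(t,\xi)$. The *height* $h(Bg)$ is the degree of the function $x$ on $C$. If it is zero, then $k(x)=k(t)$, the function $y$ is a coordinate on $C$, and all neighbours of $Bg$ have height one.

Suppose that $r=h(Bg)>0$. At each point of $\mathbb P^1(L)$, with local coordinate $z$, the form $y\,dx$ has $r$ Puiseux expansions $\varphi=f(z)\,dz$. We call them *branches*. The pole order $u(\varphi)=(-\operatorname{ord}_zf)^+$ satisfies the ultrametric inequality.

A *leaf* at a point of $\mathbb P^1(\bar k)$ is a principal part of a differential form with residue in $\Lambda$. A *ball* is a principal part considered modulo poles of order at most $2$. The *cost* of a branch is
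$$c(\varphi,\eta)=u(\varphi-\eta)\ \text{ for a leaf }\eta,\qquad c(\varphi,\eta)=\max(u(\varphi-\eta),2)-1\ \text{ for a ball }\eta.$$
A *datum* $\eta=(\eta_b)$ is a Galois-invariant choice of a leaf or a ball at every $b\in\mathbb P^1(\bar k)$, equal to the zero leaf almost everywhere. At all other points of $\mathbb P^1(L)$ we take the zero leaf. Put
$$\mathcal E(\eta)=\sum_{b\in\mathbb P^1(L)}\ \sum_{\varphi\text{ at }b}c(\varphi,\eta_b)-r.$$
If $r=0$, put $\mathcal E(\eta)=1$. A datum is *admissible* if it has exactly one ball, or has no balls and nonzero total residue.

The group $B$ acts on data, and $\mathcal E$ does not change when $(g,\eta)$ is replaced by $(bg,b\eta)$. We use two standard data, both zero away from $\infty$. At $\infty$ the datum $\mathbf f$ has the ball around $0$, and $\mathbf r_\alpha$ has the leaf $\alpha\,dz/z$.

**Lemma 1.3.1.** *(i) The formulas $v(b^{-1}\mathbf f)=B\Phi bg$ and $v(b^{-1}\mathbf r_\alpha)=B\rho_\alpha bg$ define a surjection from admissible data to neighbours of $Bg$.*

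*(ii) If $\eta$ is admissible, then $h(v(\eta))=\mathcal E(\eta)$.*

*(iii) If $\eta$ is not admissible, then $\mathcal E(\eta)\ge r$.*

*Proof.* (i) Principal parts with total residue zero come from a unique rational form. Hence every admissible datum has one of the two indicated forms.

The stabilizer of $\mathbf f$ consists of the maps $(ax+b,\,y/a+d)$, and $\Phi$ normalizes it. The stabilizer of $\mathbf r_\alpha$ projects isomorphically onto $PGL_2(k)$, so it is generated by the affine Möbius maps and by $\iota m_\alpha$. The former commute with $\rho_\alpha$ already in $A*_HB$. The latter is conjugated into $B$ by $\rho_\alpha$, because of $(\mathrm R_1)$. So $v$ is well defined.

(ii) We may assume that $r>0$ and $b=1$. For $\mathbf f$ the number $\mathcal E$ counts the poles of $y$.

For $\mathbf r_\alpha$, write $x+\alpha/y$ as the ratio of the sections $(xy+\alpha)dx$ and $y\,dx$ of $x^*\Omega^1(\infty)$, a bundle of degree $-r$. At a place $P$ where $x$ is finite, the smaller of their valuations is $\min(0,v_P(y))$. Over $\infty$ it is $\min(0,v_P(x(xy+\alpha)))$, and there
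$$y\,dx-\alpha\,dz/z=-x(xy+\alpha)\,dz,\qquad z=1/x.$$
Subtracting the sum of these minima from $-r$ gives the formula.

(iii) Assume $r>0$. Each ball contributes at least $r$ to the total cost, which settles the case of two or more balls. Otherwise $\eta$ consists of the principal parts of a rational form $\theta$. Then $y\,dx-\theta$ is a nonzero rational section of $x^*\Omega^1$, so it has at least $2r$ poles. ∎

## 2. Identities between area-preserving maps

### 2.1. Main lemma

**Lemma 2.1.1.** *Let $r=h(Bg)>0$, and let $\eta,\eta'$ be admissible data with $\mathcal E(\eta)\le r$ and $\mathcal E(\eta')<r$. Then $v(\eta)$ and $v(\eta')$ are joined by a path all of whose interior vertices have height less than $r$.*

*Proof.* Suppose that the data differ at two or more closed points. Exchanging their components at one of these points gives data $\zeta,\zeta'$ with $\mathcal E(\zeta)+\mathcal E(\zeta')<2r$. One of them has $\mathcal E<r$, so it is admissible by Lemma 1.3.1(iii). It differs from each of $\eta,\eta'$ at fewer points. By induction we may assume that the data differ at a single closed point $a$, of degree $e$.

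Let $m$ be the pole order of $\eta_a-\eta'_a$. When a ball is involved, $m$ is well defined and at least $3$, unless a leaf lies in the ball. Let $c,c'$ be the costs of a branch for $\eta,\eta'$. The sum of $c+c'$ over all branches at all points is less than $4r$.

If the data have a common ball, it contributes at least $2r$. Then $\eta_a,\eta'_a$ are leaves and $c+c'\ge m$ at each conjugate of $a$, so $e=m=1$. Using $B$ we may take $\eta=\mathbf f$ and $\eta'=m_\alpha\mathbf f$. The two vertices are adjacent, since $\Phi m_{-\alpha}\Phi^{-1}\in B\rho_\alpha B$.

From now on there is no common ball. If $e>1$, then $\eta_a,\eta_a'$ are leaves and $em\le3$. This case is Lemma 2.2.1 below, so let $e=1$.

For two leaves or two balls we have $c+c'\ge m$, hence $m\le3$. For a leaf and a ball with $m\ge4$, the cost of the leaf plus twice the cost of the ball is at least $6$ on each branch at $a$. The hypotheses make the corresponding total less than $6r$. So $m\le3$ in this case too.

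In three situations the vertices are adjacent:

(a) Two leaves with $m=1$. We may take the data to be $\mathbf r_\alpha,\mathbf r_{\alpha'}$, and $\rho_{\alpha'}=\rho_{\alpha'-\alpha}\rho_\alpha$.

(b) A leaf lying in a ball. We may take $\mathbf r_\alpha,\mathbf f$, and $\rho_\alpha=(\Phi^{-1}m_{-\alpha})\Phi$.

(c) Two balls with $m=3$. We may take $\mathbf f,S\mathbf f$ with $S=S_{\lambda x\,dx}$, $\lambda\ne0$, and $\Phi S^{-1}\Phi^{-1}\in H\Phi H$.

In the remaining cases replace each leaf at $a$ by the ball containing it. Let $c$ now be the cost of that leaf, $c_0$ the cost of the new ball, and $c'$ the cost of the other given component. The pole orders $u,u'$ of a branch relative to the two components satisfy $u=u'>m$ or $\max(u,u')=m$. This gives
$$2c_0\le c+c'\quad\text{(two leaves with }m=2,\text{ or a leaf and a ball with }m=3),$$
$$3c_0\le 2c+c'\quad\text{(two leaves with }m=3).$$
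Hence each new datum has $\mathcal E<r$. By (b) and (c), the new data give the required path. ∎

### 2.2. Points of degree two and three

**Lemma 2.2.1.** *Lemma 2.1.1 holds if $\eta,\eta'$ have no balls and differ only by a simple pole at one closed point of degree $e=2$ or $3$.*

*Proof.* We may assume that $\eta=\mathbf r_{\alpha_0}$ and that $\eta'$ is obtained by adding the leaf $\beta_0\,dz/z$ at $a$, together with its conjugates. In the notation (1.1), the elements $\alpha_0,\alpha_1,\beta_0$ are nonzero. Set
$$g_0=g,\qquad g_{i+1}=\rho_{-\alpha_{i+1}}n_{\beta_i}g_i,\qquad h_i=h(Bg_i),\qquad d_i=h_{i+1}-h_i .$$
By $(\mathrm R_e)$ this sequence has period $2e$. We have $v(\eta')=Bg_1$ and $v(\eta)=Bg_{-1}=Bg_{2e-1}$, so $d_0<0\le d_{-1}$. We will show that $Bg_1,\ldots,Bg_{2e-1}$ is the required path.

At $g_i$ let $\eta_i^-=\mathbf r_{\alpha_i}$, and let $\eta_i^+$ be obtained from it by adding $\beta_i\,dz/z$ at $a$ and its conjugates. These data give the vertices $Bg_{i-1}$ and $Bg_{i+1}$, provided that $\alpha_i\ne0$ and $\alpha_{i+1}\neq0$ respectively. For $(x,y)=g_i(t,\xi)$ put $z=x-a$ and $s=zy$, and define
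$$N_i(\gamma)=\sum_{P\in C}\min(v_P(z),v_P(s-\gamma))^+,\qquad \Delta_i=N_i(0)-N_i(\beta_i).$$
The number $N_i(\gamma)$ is the sum of $(1-u(\varphi-\gamma\,dz/z))^+$ over the branches at $a$. Therefore
$$\mathcal E(\eta_i^+)-\mathcal E(\eta_i^-)=e\Delta_i.\tag{2.1}$$
If $h_i=0$, both sides are zero.

Let us see how $N$ changes. The shear $n_\beta$ replaces $N(\gamma)$ by $N(\gamma+\beta)$. The map $\rho_\alpha$, $\alpha\neq0$, fixes $y$ and replaces $z,s$ by $z+\alpha/y,\ s+\alpha$. We have
$$N(0)=\deg x-\sum_P\min(v_P(z),-v_P(y))^+,$$
and $\rho_\alpha$ preserves the last sum. Also
$$N(\gamma)\ge\sum_P\min(-v_P(y),v_P(s-\gamma))^+,$$
with equality for $\gamma\neq0$. Consequently, if $\alpha_{i+1}$ and $\beta_i$ are nonzero, then
$$N_{i+1}(0)=N_i(\beta_i)+d_i,\qquad N_{i+1}(\beta_{i+1})\ge N_i(0).$$
So $\Delta_{i+1}\le d_i-\Delta_i$, with equality if $\beta_{i+1}\ne0$.

Suppose that $\alpha_i,\alpha_{i+1},\beta_i$ are nonzero. Then $e\Delta_i=d_i+d_{i-1}$ by (2.1), and we obtain two rules.

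1. If $(e-1)d_i<d_{i-1}$, then $\Delta_{i+1}<0$, so $\beta_{i+1}\ne0$.
2. If $\beta_{i+1}\ne0$, then $\mathcal E(\eta^+_{i+1})-h_{i+1}=(e-2)d_i-d_{i-1}$. If this number is negative, then $\alpha_{i+2}\neq0$ by Lemma 1.3.1(iii). Whenever $\alpha_{i+2}\ne0$, it equals $d_{i+1}$.

Rule 1 gives $\beta_1\ne0$. If $e=2$, all $\alpha_i$ are nonzero and $d_1=-d_{-1}\le0$. Hence $h_2\le h_1<r$.

If $e=3$, rule 2 gives $\alpha_2\ne0$, so all $\alpha_i$ are nonzero, and $d_1=d_0-d_{-1}$. Since $2d_1<d_0$, we get $\beta_2\ne0$ and $d_2=-d_{-1}$. Since $\beta_3=-\beta_0\neq0$, we get $d_3=-d_0$. Thus $h_2$, $h_3$ and $h_4=h_1-2d_{-1}$ are all at most $h_1<r$. ∎

### 2.3. The presentation

**Theorem 2.3.1.** *For any field $k$ of characteristic zero and any $\Lambda$, the group $G_\Lambda$ is the quotient of $A*_HB$ by the relations $(\mathrm R_1)$, $(\mathrm R_2)$, $(\mathrm R_3)$.*

*Proof.* Call a vertex *good* if it is joined to the vertex $B$ by a path along which the height strictly decreases. We prove by induction on $r$ that every neighbour $w$ of a good vertex $w_0$ of height $r$ is good.

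This is clear if $h(w)>r$, and in particular for $r=0$. Otherwise choose a good neighbour $w'$ of $w_0$ with $h(w')<r$. Lemma 2.1.1 joins $w'$ to $w$ through vertices of height less than $r$. Applying the induction hypothesis along this path shows that $w$ is good.

So all vertices are good. If $g\in\widetilde G$ maps to the identity of $G_\Lambda$, then $h(Bg)=0$, hence $g\in B$. Since $B$ embeds in $G_\Lambda$, we get $g=1$. ∎

### 2.4. Algebraically closed fields

**Theorem 2.4.1.** *If $k$ is algebraically closed and $\Lambda=k$, then $G_\Lambda=\mathrm{Cr}(k)$. Thus $\mathrm{Cr}(k)$ is the quotient of $A*_HB$ by $(\mathrm R_1)$ alone.*

*Proof.* For $g\in\mathrm{Cr}(k)$ define $r$ and $\mathcal E$ as before. The proofs of Lemma 1.3.1(ii),(iii) still apply. If $r=0$, then after a Möbius map we have $x=t$ and $\partial y/\partial\xi=1$, so $g\in B$. It therefore suffices, for $r>0$, to find a datum with $\mathcal E<r$.

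Differentiate in $t$ at fixed $x$. The equation $dy\wedge dx=d\xi\wedge dt$ becomes $(\partial_ty)\,dx=-d\xi$ on $C$. Consider a branch at a point of $\mathbb P^1(k)$, with ramification index $\nu$. Its first term with coefficient outside $k$ has pole order $1-1/\nu$, unless the branch belongs to the place $\xi=\infty$. In that case the order is $1+1/\nu$, and we call the branch *special*.

Let $\varphi'_j$ be obtained from the branch $\varphi_j$ by replacing $t$ with a new variable $t'$. No difference $\varphi_i-\varphi'_j$ has a zero. At points of $\mathbb P^1(k)$ this follows from the last paragraph. At other points the two branches cannot both have poles, and two generic fibres of $t$ meet only at its points of indeterminacy, which are defined over $k$. The product of all the differences is a rational section of $(\Omega^1)^{\otimes r^2}$, so
$$\sum_b\sum_{i,j}u(\varphi_i-\varphi'_j)=2r^2.\tag{2.2}$$

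Let $\delta$ be the sum of all $u(\varphi_i)$ at points outside $\mathbb P^1(k)$. Such points contribute $2r\delta$ to (2.2). For $b\in\mathbb P^1(k)$ put $u_{ij}=u(\varphi_i-\varphi'_j)$ if $i\ne j$, and $u_{jj}=1-1/\nu_j$. Note that $u_{ij}\ge1-1/\nu_j$ for all $i$.

If $\xi=\infty$ lies over $\mathbb P^1(k)$, this change of the diagonal lowers the sum by $2$. Otherwise $\delta>0$: the area form has a pole along $\xi=\infty$, so $y$ must have one. In both cases
$$\sum_{b\in\mathbb P^1(k)}\sum_{i,j}u_{ij}+r\delta<2r^2 .$$
At each $b\in\mathbb P^1(k)$ choose $j$ minimizing $A_b=\sum_iu_{ij}$. Then $\sum A_b+\delta<2r$. It remains to find at $b$ a leaf or a ball of total cost at most $A_b$.

If $\nu_j=1$ and $\varphi_j$ is not special, take its principal part. If $\nu_j=1$ and $\varphi_j$ is special, the ball containing it has total cost $A_b-(r-1)+1$. This suffices for $r\ge2$. For $r=1$ this point exhausts (2.2), and the resulting datum has $\mathcal E=0$.

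Let $\nu_j>1$. Write $\varphi_j=\eta+cz^{-\mu}dz+\cdots$, where $\mu$ is the first non-integral pole order, and let $n$ be its denominator. Then $\eta$ is defined over $k$ and $\mu\ge1-1/n$.

Call $\varphi_i$ *inner* if $u(\varphi_i-\eta)\le\mu$. For the other branches $u_{ij}=u(\varphi_i-\eta)>\mu$. By monodromy, at most a fraction $1/n$ of the inner branches have coefficient $c$ at $z^{-\mu}$, and the rest have $u_{ij}=\mu$. So the mean of $u_{ij}$ over the inner branches is at least
$$M=(1-1/n)(\mu+1/n)\le\mu.$$

If $\mu<1$, then $\mu=1-1/n=M$, and the leaf $\eta$ works. If $\mu>1$, then $M\ge1$, while $M\le A_b/r<2$. The last inequality forces $\mu\le n+1-1/n$; for $n=2$ use that $\mu$ is a half-integer less than $7/2$. This bound means $\mu-1\le M$. Hence $\max(\mu,2)-1\le M$, and the ball around $\eta$ works. ∎

## 3. Identities between operators

### 3.1. Main theorem

Let $F$ be a local field of characteristic zero and $\psi$ a nontrivial additive character. Put $\mathcal Ff(\xi)=\int f(x)\psi(-x\xi)\,dx$, with the self-dual measure.

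A *system of characters* on $\Lambda\subset\bar F$ assigns to every finite extension $E$ a homomorphism $\lambda\mapsto\chi_{E,\lambda}$ from $\Lambda\cap E$ to the characters of $E^*$. For every $F$-embedding $E\to E'$ we require
$$\chi_{E',\lambda}=\chi_{E,\lambda}\circ\operatorname{Nm}\quad(\lambda\in \Lambda\cap E),\qquad \chi_{E',\lambda'}|_{E^*}=\chi_{E,\operatorname{Tr}\lambda'}.$$

A form with residues in $\Lambda$ can be written as $\theta=dQ+\sum_a\operatorname{Tr}(\lambda_a\,dx/(x-a))$, where $a$ runs over closed points. To it we attach the elementary function
$$e_\theta(x)=\psi(Q(x))\prod_a\chi_{F(a),\lambda_a}(x-a),$$
defined up to a constant factor.

**Theorem 3.1.1.** *For every system of characters there is a unique homomorphism $U:G_\Lambda\to PU(L^2(F))$ such that $U(\Phi)=\mathcal F$, the operator $U(S_\theta)$ is multiplication by $e_\theta$, and $(U(\gamma)f)(\gamma x)=|\gamma'(x)|^{-1/2}f(x)$ for Möbius maps $\gamma$.*

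*Proof.* Up to constants we have $e_{\theta+\theta'}=e_\theta e_{\theta'}$ and $e_{\gamma^*\theta}=e_\theta\circ\gamma$. For inversion the second formula uses the trace condition. So $U$ is defined on $B$.

On $A$ we take the Weil representation [W]. It is a projective representation of $SL_2(F)\ltimes F^2$ in which $\Phi$ acts by $\mathcal F$ and $H$ acts by the formulas above. By Theorem 2.3.1 it remains to check the three relations.

Let $I=U(\iota)$, $T=\mathcal FI$ and $m=U(m_\alpha)$. In $PU$ we have $ImI=m^{-1}$ and $ITI=\mathcal F^2T^{-1}$, and $\mathcal F^2$ commutes with $I,T,m$. The two sides of $(\mathrm R_1)$ become
$$T\,(mT^{-1}m^{-1})\,I\qquad\text{and}\qquad(mT^{-1}m^{-1})\,T\,I.$$
Both $T$ and $mT^{-1}m^{-1}$ commute with dilations. The commutant of the regular representation of $F^*$ is commutative, so the two sides agree.

The relations $(\mathrm R_2)$ and $(\mathrm R_3)$ are Propositions 4.1.1 and 4.2.1. ∎

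### 3.2. Examples

1. Let $\Lambda\subset F$ be free with basis $\lambda_1,\ldots,\lambda_n$. Then arbitrary characters $\chi_1,\ldots,\chi_n$ of $F^*$ define a system, by $\chi_{E,\lambda_i}=\chi_i\circ\operatorname{Nm}$. So an identity between birational maps with indeterminate residues holds for operators with all characters.

2. Rewrite $(\mathrm R_1)$ as $\iota\rho_\alpha\iota=m_{-\alpha}\rho_\alpha m_{-\alpha}$. The left side is additive in $\alpha$, which gives the star–triangle relation
$$\rho_\alpha m_{-\alpha-\beta}\rho_\beta=m_{-\beta}\rho_{\alpha+\beta}m_{-\alpha}.\tag{3.1}$$
For $\Lambda=0$ all three families of relations are empty, so $G_0=A*_HB$. Every identity beyond those in $A$ and $B$ thus involves multiplicative characters.

3. For archimedean $F$ take $\Lambda=\mathbb C$ and $\chi_{E,\lambda}(z)=\psi(\operatorname{Tr}(\lambda\log|z|))$. By Theorem 2.4.1 we get a projective unitary representation of all of $\mathrm{Cr}(\mathbb C)$ on $L^2(\mathbb C)$.

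4. For $p$-adic $F$ take $\Lambda=\bar F$ and $\chi_{E,\lambda}(z)=\psi(\operatorname{Tr}(\lambda\log z))$, with Iwasawa's logarithm. Then $e_\theta$ is $\psi$ applied to a locally analytic primitive of $\theta$. Denote this representation by $U_\psi$.

**Corollary 3.2.1.** *For $p$-adic $F$, a word in $\Phi$, Möbius maps and rational shears is the identity map if and only if $U_\psi$ sends it to a scalar for every $\psi$.*

*Proof.* One implication is Theorem 3.1.1. For the other, let $g$ be the map defined by the word. Through a general point of $F^2$ choose an analytic germ $y=S'(x)$ whose successive images under the word are all graphs over the $x$-axis. This excludes only finitely many slopes.

Replace $\psi$ by $\psi(\tau\,\cdot)$ and apply the operators to $1_D(x)\psi(\tau S(x))$, where $D$ is a small disc. Each letter produces a multiple of the analogous function for the image germ. For $B$ this is immediate. For $\Phi$ it is the $p$-adic stationary phase formula, which is exact for large $|\tau|$.

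If the product is scalar, comparison of supports shows that $g$ preserves $x$. Thus $g=S_\theta$, and $e_\theta$ is constant for every $\psi$. Hence $\theta=0$. ∎

## 4. Identities containing field extensions

Let $E=F(a)$ have degree $e$. For characters $\chi$ of $F^*$ and $\mu$ of $E^*$, let $R(\chi)=\mathcal F^{-1}\chi^{-1}\mathcal F$, and let $D(\mu)$ be multiplication by $\mu(x-a)^{-1}$. Starting with arbitrary $\chi_0,\mu_0$, put
$$\chi_{i+1}=(\chi_i\cdot\mu_i|_{F^*})^{-1},\qquad \mu_{i+1}=(\mu_i\cdot\chi_{i+1}\circ\operatorname{Nm})^{-1}.$$
To verify $(\mathrm R_e)$ we must show that the following operator is a scalar:
$$\Pi_e=R(\chi_{2e}^{-1})D(\mu_{2e-1})\cdots R(\chi_1^{-1})D(\mu_0).$$

### 4.1. Quadratic extensions

**Proposition 4.1.1.** *The operator $\Pi_2$ is a scalar.*

*Proof.* Identify $F^2$ with $E$ by $(x,y)\mapsto x-ay$. Restriction to $y=1$ identifies $L^2(F)$ with a space $\mathcal H_\chi$ of functions on $E^*$ satisfying $f(tv)=\chi(t)^{-1}|t|^{-1}f(v)$ for $t\in F^*$. Since $E^*/F^*$ is compact, this space has an orthogonal basis $f_\lambda=\lambda^{-1}|\cdot|_E^{-1/2}$, where $\lambda|_{F^*}=\chi$. Clearly $D(\mu)f_\lambda=f_{\lambda\mu}$.

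The Fourier transform on $F^2$ with kernel $\psi(\det(v,v'))$ is an involution. The substitution $v=t(x,1)$ shows that it acts on $\mathcal H_\chi$ as $\chi(-1)R(\chi)$. By equivariance under $E^*$ it sends $f_\lambda$ to $\gamma(\lambda)f_{\lambda^*}$, where
$$\lambda^*=\lambda\cdot(\lambda|_{F^*}\circ\operatorname{Nm})^{-1},\qquad \gamma(\lambda)\gamma(\lambda^*)=1.$$

Apply $\Pi_2$ to $f_\lambda\in\mathcal H_{\chi_0}$ and put $\kappa=\lambda\mu_0$. By the recursion, the four Fourier transforms act successively on $f_\kappa$, $f_\lambda$, $f_{\kappa^*}$, $f_{\lambda^*}$. The four factors $\gamma$ cancel. The result is $f_\lambda$, up to a sign independent of $\lambda$. ∎

### 4.2. Cubic extensions

**Proposition 4.2.1.** *The operator $\Pi_3$ is a scalar.*

*Proof.* Here $F$ is non-archimedean. Let $\mathbf G$ be the group of $F$-points of the simply connected quasi-split group of type $D_4$ attached to $E$, with Borel subgroup $\mathbf B$. Its relative root system is $G_2$. The simple roots $r_0,r_1$ give subgroups $L_0=SL_2(F)$ and $L_1=SL_2(E)$, with root subgroups $u_i(\cdot)$ and Weyl elements $s_i$. The coroots identify the maximal torus with $F^*\times E^*$.

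Let $I(\chi,\mu)$ be the smooth normalized principal series. We use the following standard facts (see [C]). If $(\chi,\mu)$ is unitary with trivial stabilizer in the Weyl group, then $I(\chi,\mu)$ is irreducible. In that case the rank one intertwining integrals give isomorphisms
$$M_0:I(\chi,\mu)\to I(\chi^{-1},\mu\cdot\chi\circ\operatorname{Nm}),\qquad M_1:I(\chi,\mu)\to I(\chi\cdot\mu|_{F^*},\mu^{-1}).$$
Hence $(M_0M_1)^6$ is a scalar.

On the function $x\mapsto f(s_0u_0(x)g)$, the operator $M_0$ acts as a multiple of convolution with $\chi|\cdot|^{-1}$. By Tate's functional equation this is a nonzero multiple of $R(\chi)$. The same holds for $M_1$ over $E$, with $\mu$ in place of $\chi$.

We will construct surjections $\mathcal W$ from the spaces $I(\chi,\mu)$ onto dense subspaces of $L^2(F)$, which carry $M_0$ and $M_1$ to nonzero multiples of $R(\chi)$ and $D(\mu)$. This proves the proposition for generic unramified twists of $(\chi_0,\mu_0)$. The general case follows, because $\Pi_3$ is strongly continuous in these twists.

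Let $P$ be the standard parabolic subgroup whose Levi factor has derived group $L_0$, and let $N$ be its unipotent radical. The roots $r_1$ and $r_0+r_1$ give a quotient $E^2$ of $N$, on which $L_0$ acts in the standard way. Choose a character $\Psi$ of this quotient such that $\Psi_x(n)=\Psi(u_0(-x)nu_0(x))$ satisfies
$$\Psi_x(u_1(z))=\psi(\operatorname{Tr}((x-a)z)).$$
Since $a\notin F$, every $L_0$-conjugate of $\Psi$ is nontrivial on the root subgroups of both $r_1$ and $r_0+r_1$.

Every root in $N$ is a nonnegative combination of these two roots. So $\Psi$ is nontrivial on the stabilizer in $N$ of each point of $\mathbf B\backslash\mathbf G$ outside the open $P$-orbit. By exactness and localization for twisted coinvariants [BZ], the space $I(\chi,\mu)$ is spanned by the vectors $nf-\Psi(n)f$ together with the subspace $I^\circ$ of sections supported on the open orbit.

Let $w$ represent the reflection in $r_0+2r_1$, chosen to commute with $L_0$. Then $s_0w$ represents the longest element. Define
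$$\mathcal Wf(l)=\lim_{N_0}\int_{N_0}f(lwn)\Psi(n)^{-1}dn,\qquad l\in L_0,$$
where $N_0$ runs over increasing compact open subgroups of $N$. The limit stabilizes on both kinds of spanning vectors, and it vanishes on the first kind. The map $\mathcal W$ sends $I^\circ$ onto the principal series of $L_0$ with character $\chi$. We regard the latter as a dense subspace of $L^2(F)$ by setting $l=s_0u_0(x)$.

It suffices to compute the effect of $M_0,M_1$ for $f\in I^\circ$. The operator $M_0$ acts only on the variable $l$, so it becomes a multiple of $R(\chi)$.

For $M_1$ write $s_0w=s_1w'$. Then $w'u_1(z)=u_1(\epsilon z)w'$ for a constant $\epsilon\in E^*$. Let $N'$ be the product of the root subgroups of $N$ other than that of $r_1$. We have
$$\mathcal Wf(x)=\int_{N'}\Psi_x(n')^{-1}\int_E f\big(s_1u_1(\epsilon z)\,w'n'u_0(x)\big)\,\psi(-\operatorname{Tr}((x-a)z))\,dz\,dn'.$$
Fix $x$. The point $\mathbf Bw'n'u_0(x)$ lies outside the open orbit. Hence $f$ vanishes on all of $L_1w'n'u_0(x)$ unless $n'$ lies in a compact set, and the same is true of $M_1f$. The displayed formula therefore also holds for $M_1f$, with the inner integral taken over a sufficiently large disc.

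The inner integral is a Fourier transform over $E$, evaluated at $(x-a)/\epsilon$. Passing from $f$ to $M_1f$ multiplies it by a nonzero constant times $\mu(x-a)^{-1}$. So $M_1$ becomes a multiple of $D(\mu)$. ∎

## 5. Finite fields

Let $K$ be a number field and let $\Lambda\subset\bar K$ be finitely generated and Galois-stable. Consider a prime of $K$ with residue field $\mathbb F_q$, and choose a place of $\bar K$ above it, with Frobenius $\mathrm{Fr}$. As in [KP], let $X$ be the direct limit of the character groups of the $\mathbb F_{q^d}^*$ under the norm maps.

Choose a nontrivial character $\psi$ of $\mathbb F_q$ and a homomorphism $\lambda\mapsto\chi_\lambda$ from $\Lambda$ to $X$ with $\chi_{\mathrm{Fr}\lambda}^q=\chi_\lambda$. At primes of good reduction, the formulas of 3.1 define unitary operators on functions on $\mathbb F_q$. We give $e_\theta$ the value $1$ at the poles of $\theta$, and we complete Möbius maps to permutations of $\mathbb F_q$.

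**Theorem 5.1.** *Suppose that a word in $\Phi$ and elements of $B$ is the identity in $\mathrm{Cr}(K)$. Then there is a constant $C$ such that, for almost all primes and all choices of characters, the corresponding operator differs from a scalar by an operator of rank at most $C$.*

*Proof.* By Theorem 2.3.1 the identity follows from finitely many defining relations, all of which have good reduction at almost all primes. It suffices to verify each of them up to nonzero scalars and operators of bounded rank.

The relations in $B$ hold outside a bounded set of points. Those in $A$ hold by the finite Weil representation. The proof of $(\mathrm R_1)$ applies to functions on $\mathbb F_q^*$.

Consider $(\mathrm R_e)$, and suppose first that the prime is inert in $K(a)$. For $e=2$ the proof in 4.1 applies to all but boundedly many basis vectors, namely those for which the trivial character does not occur. For $e=3$ the proof in 4.2 applies with sums in place of integrals. Here $M_0$ and $M_1$ are sums over root subgroups, and they satisfy the braid relation of length six for all characters. The map $\mathcal W$ carries them, up to bounded rank, to multiples of $R(\chi)$ and $D(\mu)$. The multipliers are Gauss sums up to roots of unity, so they are nonzero. The resulting braid relation is equivalent to $(\mathrm R_3)$.

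If the prime is not inert, factor $n_\beta$ according to the Frobenius orbits on the conjugates of $a$. In the notation of Lemma 1.2.1, $\sigma$ and the products of the $\tau_j$ over these orbits are Coxeter generators of the Frobenius-fixed part of the Weyl group. The corresponding operators satisfy its defining relations, by (3.1) and the inert case. That subgroup contains $\sigma\prod\tau_j$, so they satisfy $(\mathrm R_e)$. ∎
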